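\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\bbR}{\mathbb{R}}
\newcommand{\bbC}{\mathbb{C}}
\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\E}{\mathsf{E}}
\newcommand{\F}{\mathsf{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\m}{\mathfrak{m}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\rank}{rank}

\title{Square sums of spectral gaps for multidimensional Schr\"odinger operators}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We bound the spectral gaps of $-\Delta+V$ on $\bbR^d$ for an arbitrary bounded real potential $V$. In every dimension, the squared lengths of the gaps in an energy window $(E,2E)$ add up to at most a constant times the mean square of $V$, uniformly for large $E$. Separable examples show that the dependence on the mean square is optimal. For $d\ge2$, individual gaps shrink like a power of the energy, so the gap lengths belong to $\ell^p$ for every $p>2$. These bounds are substitutes for the Bethe--Sommerfeld property, which fails for general bounded potentials. The main tool is a sum rule for the complex eigenvalues of a Hermitian matrix pencil.
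\end{abstract}

\maketitle

\section{Introduction}

We consider Schr\"odinger operators
\[
H=-\Delta+V \quad\text{on } L^2(\bbR^d),
\]
where $V$ is real-valued and bounded. No smoothness, periodicity or ergodicity is assumed. We write $\E=\sigma_{\mathrm{ess}}(H)$, and by a gap we mean a bounded component of $\bbR\setminus\E$. The question addressed here is how large the gaps can be. Perturbation theory places $\E$ within Hausdorff distance $\|V\|_\infty$ of $[0,\infty)$, so every gap $g$ obeys
\begin{equation}\label{trivial}
|g|\le 2\|V\|_\infty .
\end{equation}

In one dimension much more is known. The gap lengths of a periodic operator with a locally square-integrable potential are square summable \cite{MO}, with two-sided estimates in terms of the $L^2$ norm of the potential \cite{Kor}. For nonperiodic half-line operators, the size of the gaps is controlled through the Martin function of the essential spectrum. Its subleading coefficient is bounded by the lower mean of the potential for Schr\"odinger operators \cite{EL}, and by the lower mean square of the coefficient for Dirac operators \cite{EGL}.

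For $d\ge 2$, work on gaps has centered on the Bethe--Sommerfeld conjecture. A smooth periodic potential produces only finitely many gaps \cite{Par}; see \cite{Kuc} for the history. The same holds for quasi-periodic trigonometric polynomials with generic frequencies \cite{KPS}. Some structure is necessary for this, since in every dimension there are bounded almost periodic potentials whose spectrum is a Cantor set of measure zero \cite{DFG,DF}. This raises the problem of what survives for a general bounded potential. We know of no published improvement of \eqref{trivial} in that generality when $d\ge2$.

Our main result is that the one-dimensional square sum bound holds in every dimension, on each dyadic window of energies. Define the lower mean square of $V$ by
\[
\m(V)=\liminf_{L\to\infty}\ \inf_{x\in\bbR^d}\ \frac1{L^d}\int_{x+[0,L]^d}V^2 ,
\]
and for $E>0$ let $\cG(E)$ be the set of components of $(E,2E)\setminus\E$.

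\begin{theorem}\label{thmmain}
For all $d\ge1$ and $M\ge1$ there is a constant $C=C(d,M)$ with the following property. If $V$ is bounded, $E>0$, and $V\ge -ME$, then
\begin{equation}\label{main}
\sum_{g\in\cG(E)}|g|^2\le C\,\m(V).
\end{equation}
\end{theorem}

From \eqref{trivial} one only obtains the bound $2\|V\|_\infty E$ for this sum. By \eqref{main}, the window contains at most $C\m(V)/\delta^2$ gaps longer than $\delta$, however high the energy. Gaps much longer than $\m(V)/E$ can therefore occupy only a small fraction of the window. In view of the periodic theory one might expect a better bound when $d\ge2$, but this scale is attained in every dimension:

\begin{example}\label{xmplsharp}
For all integers $d,n\ge1$ there is a smooth quasi-periodic potential $V$ on $\bbR^d$, with $\|V\|_\infty\le 2d$ and $\m(V)\le C_d/n$, such that $\cG(1)$ consists of $n$ intervals of length $1/(2n)$.
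\end{example}

Thus, for $M\ge 2d$, the right side of \eqref{main} cannot be replaced by $o(\m(V))$ as $\m(V)/E^2\to0$. Also, no bound $\sum|g|^p\le C\m(V)^{p/2}$ holds with $p<2$.

The dimension does matter for a single gap. For $d=1$, the potential $2\cos(2kx)$ opens a gap near $k^2$ whose length tends to $2$ as $k\to\infty$. Nothing of the kind happens in higher dimensions:

\begin{theorem}\label{thmsingle}
Let $\beta=1/3$ if $d\ge3$ and $\beta=1/6$ if $d=2$. If $E\ge\|V\|_\infty$, then every $g\in\cG(E)$ obeys
\begin{equation}\label{single}
|g|\le C_d\,\|V\|_\infty\Big(\frac{\|V\|_\infty}{E}\Big)^{\beta}.
\end{equation}
\end{theorem}

Together, the two theorems control all gaps at once.

\begin{corollary}\label{corlp}
Let $d\ge2$ and let $V$ be bounded. For every $p>2$,
\[
\sum_g|g|^p\le C_{d,p}\|V\|_\infty^p ,
\]
where the sum is over all gaps. Moreover, $\sum_{g\subset(-\infty,E)}|g|^2=O(\log E)$ as $E\to\infty$.
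\end{corollary}

Two points are not settled here. We do not know whether the logarithm in Corollary~\ref{corlp} can be removed, and we do not claim that the exponents in Theorem~\ref{thmsingle} are optimal.

The one-dimensional results rely on the fact that the exponential growth rate of solutions is a positive harmonic function of the energy. In higher dimensions there is one growth rate for each transverse channel. Their sum is still harmonic, a fact used for periodic matrix potentials in \cite{CK}. However, new channels open at every energy, and a closed channel may decay more slowly after the perturbation. The difference between the perturbed and free sums therefore has no sign. We replace the sum by a nonlinear function of the spectral data. This leads to the following inequality, in which $\|\cdot\|_2$ is the Hilbert--Schmidt norm and $dA$ is area measure.

\begin{theorem}\label{thmpencil}
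Let $A_0,B,W$ be Hermitian $N\times N$ matrices with $A_0B=BA_0$, and let $\lambda_1(\zeta),\dots,\lambda_N(\zeta)$ be the eigenvalues of $A_0+W+\zeta B$. Then
\begin{equation}\label{sumrule}
\int_{\bbC_+}\sum_{j=1}^N\Big|\lambda_j'(\zeta)-\frac{\Im\lambda_j(\zeta)}{\Im\zeta}\Big|^2dA(\zeta)\le\frac\pi2\|W\|_2^2 .
\end{equation}
\end{theorem}

The eigenvalues are locally holomorphic outside a finite set, so the integrand is defined almost everywhere. The right side does not involve $A_0$, which in our application contains the channel thresholds.

Several ingredients have precedents. The bound \eqref{sumrule} is read off from the first nontrivial term of a positive function at infinity, as are the inequalities of \cite{MO,EL,EGL}; here the function is superharmonic rather than harmonic. Dirichlet integrals of the quasimomentum are used for one-dimensional gap estimates in \cite{KK,Kor}. Trace formulas obtained by complexifying the coefficient of a diagonal operator appear in \cite{Den}. Complex quasimomenta go back to Thomas \cite{Tho}, and the ratio between the imaginary part of the energy and the growth rate appears in Kotani theory \cite{Kot}. The proof of Theorem~\ref{thmsingle} uses the classical $f$-sum rule for insulators \cite{Kohn}.

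Section~\ref{secmatrix} replaces $H$ by finite matrices, and Section~\ref{secpencil} proves Theorem~\ref{thmpencil}. In Section~\ref{secchannels} we count open channels at complex energies and prove Theorem~\ref{thmmain}. Theorem~\ref{thmsingle} and Corollary~\ref{corlp} are proved in Section~\ref{secsingle}, and Example~\ref{xmplsharp} is constructed in Section~\ref{secexample}.

\section{Finite matrix models}\label{secmatrix}

The inequalities \eqref{main} and \eqref{single} are invariant under the scaling $V(x)\mapsto E^{-1}V(x/\sqrt E)$. In their proofs we therefore take $E=1$ and $V\ge-M$, and we write $\cG=\cG(1)$. Unless indicated otherwise, positive constants $C,a_0,a_1$ depend only on $d$ and $M$.

Choose cubes $\Lambda$ with side lengths $L\to\infty$ such that
\[
s_L^2:=L^{-d}\int_\Lambda V^2\to\m(V).
\]
The symbol $o(\cdot)$ refers to this limit, with $V$ and the gaps under consideration fixed. Identify opposite faces of $\Lambda$, and on the resulting torus let
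\[
H_L(c)=(-i\nabla+ce_1)^2+V,\qquad -3\le c\le3 .
\]
Put $R=M+10$ and
\[
\Xi=\{\xi\in(2\pi/L)\bbZ^d:|\xi|\le R\},\qquad N=\#\Xi ,
\]
so that $N$ is comparable to $L^d$. Let $P$ be the orthogonal projection onto the span of $\{e^{i\xi\cdot x}:\xi\in\Xi\}$, and let $Q=1-P$. On the range of $P$ define
\[
A_0=\operatorname{diag}(|\xi|^2),\qquad B=\operatorname{diag}(2\xi_1),\qquad W=PVP,
\]
and for $\zeta\in\bbC$,
\[
K(\zeta)=A_0+W+\zeta B+\zeta^2 .
\]
For real $c$, the matrix $K(c)$ is the compression of $H_L(c)$. Since plane waves have constant modulus,
\begin{equation}\label{HS}
\|W\|_2^2\le\|VP\|_2^2=Ns_L^2 .
\end{equation}

Passing to the torus creates only a few eigenvalues in the gaps:

\begin{lemma}\label{lemtorus}
If $I\subset(1,2)\setminus\E$ is a compact interval, then $H_L(c)$ has $o(N)$ eigenvalues in $I$, uniformly in $c$.
\end{lemma}

\begin{proof}
Let $\Pi$ be the spectral projection of $H$ for a compact neighborhood of $I$ disjoint from $\E$. It has finite rank. Choose a smooth $\chi$, compactly supported in the interior of $\Lambda$, with $0\le\chi\le1$ and $|\nabla\chi|+|\Delta\chi|\le CL^{-1/2}$, and with $\chi=1$ outside a boundary layer of width $\sqrt L$.

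Let $u_1,\dots,u_r$ be orthonormal eigenfunctions of $H_L(c)$ with eigenvalues $t_j\in I$. The functions $\tilde u_j=e^{icx_1}u_j$ solve $(-\Delta+V)\tilde u_j=t_j\tilde u_j$ in $\Lambda$, and $\|\nabla\tilde u_j\|^2\le M+2$. Hence $\|(H-t_j)\chi\tilde u_j\|=O(L^{-1/2})$, which gives
\[
\|\chi u_j\|\le\|\Pi\chi\tilde u_j\|+o(1).
\]
Let $P'$ be the Fourier projection onto $|\xi+ce_1|\le4\sqrt{M+2}$. Then $\|(1-P')u_j\|\le1/4$, so for large $L$,
\[
\tfrac12\le\|\Pi\chi\tilde u_j\|+\|(1-\chi)P'u_j\| .
\]
Squaring and summing over $j$ yields
\[
r/8\le\rank\Pi+\|(1-\chi)P'\|_2^2=O(L^{d-1/2}).\qedhere
\]
\end{proof}

Let $\nu_H(t,c)$ and $\nu_K(t,c)$ be the numbers of eigenvalues of $H_L(c)$ and $K(c)$ in $(-\infty,t]$. The error made by the compression is quadratic in $V$:

\begin{lemma}\label{lemcompress}
For $|c|\le3$ and $t\le3$,
\begin{equation}\label{compsup}
\nu_K(t,c)\le\nu_H(t,c)\le\nu_K(t+\|V\|_\infty^2,c).
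\end{equation}
Moreover,
\begin{equation}\label{compint}
\int_{-\infty}^3\big(\nu_H(t,c)-\nu_K(t,c)\big)\,dt\le Ns_L^2 .
\end{equation}
\end{lemma}

\begin{proof}
The first inequality is the min-max principle. Put $Y=PVQVP\ge0$. By the Cauchy--Schwarz inequality $PVQ+QVP\ge-Y-Q$, so
\[
H_L(c)\ge(K(c)-Y)\oplus(QH_L(c)Q-1).
\]
The second summand is bounded below by $(R-3)^2-M-1>3$. Since $\|Y\|\le\|V\|_\infty^2$, this proves \eqref{compsup}. It also gives
\[
\tr(3-H_L(c))_+\le\tr(3-K(c)+Y)_+\le\tr(3-K(c))_++\tr Y .
\]
This implies \eqref{compint}, because $\tr Y\le\|VP\|_2^2$.
\end{proof}

For $g\in\cG$, let $t_g$ be its midpoint and put $\delta_g=|g|/8$. Let $r_g(c)$ be the number of eigenvalues of $K(c)$ in $(t_g-2\delta_g,t_g+2\delta_g)$, and set
\[
\rho_g=\frac1N\int_{-3}^3r_g(c)\,dc .
\]

\begin{corollary}\label{corrho}
For every finite set $\cG'\subset\cG$, we have $\sum_{g\in\cG'}\delta_g\rho_g\le6s_L^2+o(1)$.
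\end{corollary}

\begin{proof}
For $t\in[t_g-3\delta_g,t_g-2\delta_g]$, Lemma~\ref{lemtorus} and \eqref{compsup} give
\[
r_g(c)\le\nu_H(t_g+2\delta_g,c)-\nu_K(t,c)=\nu_H(t,c)-\nu_K(t,c)+o(N).
\]
Integrate over these $t$, sum over $g$, apply \eqref{compint}, and integrate over $c$.
\end{proof}

\section{A sum rule for Hermitian pencils}\label{secpencil}

In this section $A_0,B,W$ are arbitrary matrices as in Theorem~\ref{thmpencil}. We write $A=A_0+W$, $\zeta=c+i\eta\in\bbC_+$, and
\[
e_j=\lambda_j'-\frac{\Im\lambda_j}{\eta},\qquad
u(\zeta)=\eta\tr B^2-\frac1\eta\sum_{j=1}^N(\Im\lambda_j(\zeta))^2 .
\]

\begin{lemma}\label{lemsuper}
The function $u$ is nonnegative and superharmonic on $\bbC_+$. Outside a finite set,
\begin{equation}\label{laplacian}
-\Delta u=\frac2\eta\sum_j|e_j|^2 .
\end{equation}
Moreover, $\lim_{\eta\to\infty}\eta\,u(i\eta)$ exists and is at most $\|W\|_2^2$.
\end{lemma}

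\begin{proof}
By Schur's theorem $A+\zeta B=D+Z$, where in a suitable orthonormal basis $D$ is diagonal with entries $\lambda_j$ and $Z$ is strictly upper triangular. Taking Hilbert--Schmidt norms of the imaginary parts gives $\eta^2\tr B^2=\sum(\Im\lambda_j)^2+\frac12\|Z\|_2^2$. Thus
\begin{equation}\label{schur}
\|Z\|_2^2=2\eta\,u(\zeta),
\end{equation}
and in particular $u\ge0$.

For any harmonic function $h$,
\[
\Delta\frac{h^2}{\eta}=\frac2\eta\Big|\nabla h-\frac h\eta\nabla\eta\Big|^2 .
\]
For $h=\Im\lambda_j$ we have $\nabla h=(\Im\lambda_j',\Re\lambda_j')$. This proves \eqref{laplacian} wherever the eigenvalues are locally holomorphic. Since $u$ is continuous, the finitely many remaining points are removable, and $u$ is superharmonic.

The real part of the identity $\sum\lambda_j(i\eta)^2=\tr(A+i\eta B)^2$ can be written as
\[
\eta\,u(i\eta)=\|A\|_2^2-\sum_j(\Re\lambda_j(i\eta))^2 .
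\]
Let $A_B=\sum\Pi A\Pi$, where $\Pi$ runs over the eigenprojections of $B$. By Rellich's theorem \cite[Chapter II]{Kato}, for small complex $\tau$ the eigenvalues of $B+\tau A$ are $b_j+\alpha_j\tau+O(\tau^2)$. Here the $b_j$ are the eigenvalues of $B$ and the $\alpha_j$ are those of $A_B$. Hence $\lambda_j(i\eta)=i\eta b_j+\alpha_j+O(1/\eta)$, and $\eta\,u(i\eta)\to\|A\|_2^2-\|A_B\|_2^2$. The matrix $A_B$ is the orthogonal projection of $A$ onto the commutant of $B$, which contains $A_0$. So the limit equals $\|A-A_B\|_2^2\le\|W\|_2^2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmpencil}]
Let $\mu=-\Delta u$, a positive measure on $\bbC_+$. The greatest harmonic minorant of $u$ lies between $0$ and $\eta\tr B^2$, so it is a multiple of $\eta$. It vanishes because $u(i\eta)\to0$. By the Riesz decomposition \cite[Chapter 4]{AG},
\begin{equation}\label{riesz}
u(\zeta)=\frac1{2\pi}\int\log\Big|\frac{\zeta-\bar\omega}{\zeta-\omega}\Big|\,d\mu(\omega).
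\end{equation}
At $\zeta=i\eta$, the logarithm multiplied by $\eta$ tends to $2\Im\omega$ as $\eta\to\infty$. Fatou's lemma and Lemma~\ref{lemsuper} give
\begin{equation}\label{moment}
\int\Im\omega\,d\mu(\omega)\le\pi\|W\|_2^2 .
\end{equation}
Together with \eqref{laplacian}, this proves \eqref{sumrule}.
\end{proof}

Eigenvalues of nonnormal matrices can be very sensitive to perturbations. The same function shows that they are stable on average in $\zeta$. Let $\lambda_j^0(\zeta)$ be the eigenvalues of $A_0+\zeta B$, and let $\Theta(\zeta)$ be the minimum of $\sum_j|\lambda_j(\zeta)-\lambda^0_{j}(\zeta)|^2$ over all orderings.

\begin{lemma}\label{lemstable}
For every bounded interval $J$ and every $\eta>0$,
\[
\int_J\Theta(c+i\eta)\,dc\le(2|J|+4\pi\eta)\|W\|_2^2 .
\]
\end{lemma}

\begin{proof}
The matrices $D$ and $A_0+\zeta B$ are normal, and their difference is $W-Z$. By the Hoffman--Wielandt inequality \cite[Theorem VI.4.1]{Bha} and \eqref{schur},
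\[
\Theta\le\|W-Z\|_2^2\le2\|W\|_2^2+4\eta u .
\]
The integral over $c\in\bbR$ of the logarithm in \eqref{riesz} is $2\pi\min(\eta,\Im\omega)$. So \eqref{moment} gives $\int u(c+i\eta)\,dc\le\pi\|W\|_2^2$.
\end{proof}

\section{Open channels}\label{secchannels}

We return to the matrices of Section~\ref{secmatrix} and study the curve
\[
\det(K(\zeta)-z)=0,\qquad \zeta=c+i\eta,\quad z=t+iy .
\]
Its points above $\zeta$ are $z_j(\zeta)=\lambda_j(\zeta)+\zeta^2$. For $z\in\bbC_+$, the determinant is a monic polynomial of degree $2N$ in $\zeta$ with no real roots. Let $\zeta_k(z)$ be its roots in $\bbC_+$, repeated according to multiplicity.

The determinant has a constant leading coefficient in each variable, so each of its irreducible factors involves both variables. Apart from finitely many points, each component of the curve is therefore locally a graph over either coordinate, and it is counted with the same multiplicity in both descriptions. This allows us to change variables on the curve by $dA(z)=|z_j'(\zeta)|^2dA(\zeta)$.

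For $\eta>0$ we define the velocity at a point of the curve by
\[
v=\frac y\eta=\frac{\Im\lambda_j}{\eta}+2c .
\]
Since $\Im\lambda_j$ lies in the numerical range of $\eta B$, we have
\begin{equation}\label{zprime}
|v|\le2R+2|c|,\qquad z_j'=v+2i\eta+e_j .
\end{equation}
In the coordinate $z$, put
\[
\varepsilon_k(z)=1-(v+2i\eta)\zeta_k'(z),\qquad \cE(z)=\Big(\frac1N\sum_k|\varepsilon_k(z)|^2\Big)^{1/2}.
\]
At corresponding points, $\varepsilon_k=e_j/z_j'$. Theorem~\ref{thmpencil} and \eqref{HS} thus give
\begin{equation}\label{energy}
\int_{\bbC_+}\cE^2\,dA\le\frac\pi2s_L^2 .
\end{equation}

Fix smooth functions $\theta,f:\bbR\to[0,1]$. We require $\theta=1$ on $[-1,1]$ and $\theta=0$ outside $(-2,2)$, while $f=0$ on $(-\infty,\frac12]$ and $f=1$ on $[1,\infty)$. Define
\[
n(z)=\frac1N\sum_k\theta(\Re\zeta_k(z))\,f\Big(\frac{y}{\Im\zeta_k(z)}\Big),\qquad z\in\bbC_+ .
\]
This is a smoothed count of the open channels, meaning the roots whose velocity is not small. It is continuous, and smooth outside a finite set. The next three lemmas show that $n$ varies slowly where $\cE$ is small, that it is bounded below on average away from the real line, and that it is small just above a gap.

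\begin{lemma}\label{lemgrad}
There is an absolute constant $C_1$ such that for $0<y\le1$, outside a finite set,
\[
|\nabla n(z)|\le C_1\Big(1+\frac{\cE(z)}y\Big).
\]
\end{lemma}

\begin{proof}
Only roots with $v\ge1/2$ contribute. For these,
\[
|\nabla\Re\zeta_k|=|\zeta_k'|\le2(1+|\varepsilon_k|).
\]
Since $\nabla v=(\nabla y-v\nabla\Im\zeta_k)/\eta$, we also have
\[
|\nabla v|=\frac{|1-v\zeta_k'|}{\eta}\le\frac{|\varepsilon_k|}\eta+2|\zeta_k'| .
\]
If $f'(v)\ne0$, then $v\le1$ and so $\eta\ge y$. Each summand in $n$ therefore has gradient at most an absolute constant times $1+|\varepsilon_k|/y$. There are at most $2N$ summands, and the Cauchy--Schwarz inequality finishes the proof.
\end{proof}

\begin{lemma}\label{lemtop}
There is $a_0>0$ with the following property. For each $w\in(0,\frac14]$ there is a constant $C_w=C(w,d,M)$ such that, for all large $L$ and all $t\in[1,2]$, the square $S=[t,t+w]+i[w,2w]$ obeys
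\[
\frac1{w^2}\int_Sn\,dA\ge a_0-C_ws_L .
\]
\end{lemma}

\begin{proof}
Let $n^0$ be the function $n$ for $W=0$, and write $\xi=(\xi_1,\xi')$. In that case the roots in $\bbC_+$ and their velocities are
\[
\zeta=-\xi_1+\s_{\xi'},\qquad v=2\Re\s_{\xi'},\qquad\text{where } \s_{\xi'}=\sqrt{z-|\xi'|^2}\in\bbC_+ .
\]
For $z\in S$ and $|\xi'|\le\frac12$ we have $\frac12\le\Re\s_{\xi'}\le2$. Every lattice point with $|\xi'|\le\frac12$ and $|\xi_1-\Re\s_{\xi'}|\le1$ then belongs to $\Xi$ and contributes $1/N$ to $n^0(z)$. Hence $n^0\ge2a_0$ on $S$ for large $L$, with $a_0$ independent of $w$.

Choose a smooth $\phi$ with $0\le\phi\le\chi_S$, $\int\phi\,dA\ge w^2/2$ and $|\nabla\phi|\le C/w$. Put $\Phi(\zeta,z)=\phi(z)\theta(c)f(y/\eta)$. By the change of variables,
\[
\int\phi n\,dA=\frac1N\int_{\bbC_+}\sum_j\Phi(\zeta,z_j(\zeta))\,|z_j'(\zeta)|^2\,dA(\zeta).
\]
By \eqref{zprime} and the supports of $\phi,\theta,f$, the integrand vanishes outside the rectangle
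\[
\mathcal K=\Big\{|c|\le2,\ \frac{w}{2R+4}\le\eta\le1\Big\}.
\]
On $\mathcal K$, \eqref{zprime} gives $|z_j'|^2\ge|v+2i\eta|^2-C|e_j|$. The function
\[
z\mapsto\Phi(\zeta,z)\,|y/\eta+2i\eta|^2
\]
is Lipschitz with constant $C_w$, uniformly for $\zeta\in\mathcal K$. The same change of variables applies for $W=0$, where all $e_j$ vanish. Comparing the two integrals, we obtain
\[
\int\phi n\,dA\ge\int\phi n^0\,dA-\frac{C_w}{\sqrt N}\int_{\mathcal K}\Big(\Big(\sum_j|e_j|^2\Big)^{1/2}+\Theta^{1/2}\Big)dA .
\]
The first term on the right is at least $a_0w^2$. By Theorem~\ref{thmpencil}, Lemma~\ref{lemstable} and \eqref{HS}, the subtracted term is at most $C_ws_L$.
\end{proof}

\begin{lemma}\label{lembottom}
Let $0<\kappa\le1/(16(2R+7))$. There is $C_\kappa$ such that for every $g\in\cG$,
\[
n(t+i\kappa\delta_g)\le C_\kappa\frac{\rho_g}{\delta_g}\qquad\text{whenever }|t-t_g|\le\delta_g .
\]
\end{lemma}

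\begin{proof}
Write $\delta=\delta_g$ and $z=t+i\kappa\delta$, and fix $c\in[-3,3]$. Split $(K(c)-z)^{-1}=G_1+G_2$, where $G_2$ is the part belonging to the eigenvalues in $(t_g-2\delta,t_g+2\delta)$. Then
\[
\|G_1\|\le\frac1\delta,\qquad\|G_2\|\le\frac1{\kappa\delta},\qquad\rank G_2=r_g(c).
\]
On the disk $|\zeta-c|\le8\kappa\delta$, the matrix $X=K(\zeta)-K(c)=(\zeta-c)(B+\zeta+c)$ has norm at most $\delta/2$. There we can factor
\[
\det(K(\zeta)-z)=\det(K(c)-z)\,\det(1+G_1X)\,\det\big(1+(1+G_1X)^{-1}G_2X\big).
\]
The first two factors do not vanish. The third equals $1$ at $\zeta=c$ and has modulus at most $(1+1/\kappa)^{r_g(c)}$. By Jensen's formula, at most $C_\kappa r_g(c)$ roots lie in the disk $|\zeta-c|\le4\kappa\delta$.

A root that contributes to $n(z)$ has $|\Re\zeta|\le2$ and $0<\Im\zeta\le2\kappa\delta$. It lies in this smaller disk whenever $|c-\Re\zeta|\le2\kappa\delta$. Integrating over $c\in[-3,3]$ gives $4\kappa\delta\,n(z)\le C_\kappa\rho_g$.
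\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmmain}]
Fix $w\in(0,\frac14]$ with $C_1w\le a_0/20$, and then fix $\kappa\le w$ as in Lemma~\ref{lembottom}. Both depend only on $d$ and $M$. Since $\sum_{g\in\cG}|g|^2\le1$, we may assume that $\m(V)$ is smaller than any given constant depending on $d$ and $M$.

Put
\[
\bar n(t)=\frac1w\int_w^{2w}n(t+iy)\,dy .
\]
Integrating Lemma~\ref{lemgrad} along horizontal lines and using \eqref{energy}, we find
\[
|\bar n(t')-\bar n(t)|\le C_1w+Cs_L\qquad\text{for } t\le t'\le t+w .
\]
Average over $t'$ and apply Lemma~\ref{lemtop}. For small $\m(V)$ and large $L$, this gives
\begin{equation}\label{nbar}
\bar n(t)\ge\tfrac34a_0\qquad\text{for all }t\in[1,2].
\end{equation}

Now let $g\in\cG$ and $|t-t_g|\le\delta_g$. Integrating Lemma~\ref{lemgrad} along the vertical line through $t$ gives
\[
\bar n(t)\le n(t+i\kappa\delta_g)+2C_1w+C_1\int_{\kappa\delta_g}^{2w}\frac{\cE(t+iy)}y\,dy .
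\]
By \eqref{nbar}, Lemma~\ref{lembottom} and the Cauchy--Schwarz inequality,
\[
\frac{a_0}2\le C\frac{\rho_g}{\delta_g}+C\Big(\frac1{\delta_g}\int_0^\infty\cE(t+iy)^2\,dy\Big)^{1/2}.
\]
One of the two terms on the right is at least $a_0/4$, so
\[
\delta_g\le C\rho_g+C\int_0^\infty\cE(t+iy)^2\,dy .
\]
Integrate over $|t-t_g|\le\delta_g$ and sum over a finite set $\cG'\subset\cG$. The vertical strips above different gaps are disjoint. Corollary~\ref{corrho} and \eqref{energy} therefore give
\[
\sum_{g\in\cG'}\delta_g^2\le C\sum_{g\in\cG'}\delta_g\rho_g+C\int_{\bbC_+}\cE^2\,dA\le Cs_L^2+o(1).
\]
Letting $L\to\infty$ and then exhausting $\cG$ completes the proof.
\end{proof}

\section{Individual gaps}\label{secsingle}

In this section $d\ge2$, $M=1$, and $\epsilon=\|V\|_\infty\le1$. We set $\alpha=\min(2,(d+1)/2)$, so that $\beta=(\alpha-1)/3$.

Fix $g\in\cG$. For $c\in[-1,1]$, let $\Pi_s$ be the spectral projection of $K(c)$ for $[t_g-s,t_g+s]$. The following estimate uses the curvature of the sphere. The commutator with $B$ suppresses small momentum transfers, for which the two energy shells would nearly coincide.

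\begin{lemma}\label{lemshell}
For each $s\ge\epsilon>0$ and all large $L$, uniformly in $c$,
\[
\|\Pi_s[W,B]\Pi_s\|_2^2\le C\epsilon^2s^\alpha N .
\]
\end{lemma}

\begin{proof}
Let $K^0=K(c)-W$ and $\Omega=s(K^0-t_g+is)^{-1}$. Since $\|W\|\le s$, we have $\|\Omega^{-1}\Pi_s\|\le3$. Hence
\[
\|\Pi_s[W,B]\Pi_s\|_2\le9\|\Omega^*[W,B]\Omega\|_2 .
\]
The entry of $[W,B]$ at $(\xi+m,\xi)$ has modulus $2|m_1||\hat V(m)|$, and the Fourier coefficients of $V$ on the torus obey $\sum|\hat V(m)|^2\le\epsilon^2$. Put
\[
\omega(\xi)=\frac{s^2}{(|\xi|^2-t_g)^2+s^2}.
\]
We need to bound $|m|^2\sum_{\xi\in\Xi}\omega(\xi+ce_1)\,\omega(\xi+ce_1+m)$ by $Cs^\alpha N$ for $|m|\le2R$. Since $\omega$ is Lipschitz, comparison with Riemann sums reduces this to
\begin{equation}\label{overlap}
|m|^2\int_{|\xi|\le R+2}\omega(\xi)\,\omega(\xi+m)\,d\xi\le Cs^\alpha,\qquad 0<|m|\le2R .
\end{equation}

For $a,b>0$, let $U(a,b)$ be the set of $\xi$ with
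\[
|\xi|\le R+2,\qquad\big||\xi|^2-t_g\big|\le a,\qquad\big||\xi+m|^2-t_g\big|\le b .
\]
We claim that $|m|^2|U(a,b)|\le C(ab)^{\alpha/2}$. This is clear if $a,b\ge\frac12$. Otherwise we drop the first condition and use the symmetry $\xi\mapsto-\xi-m$ to assume that $a\le b$ and $a\le\frac12$. The set then lies in a spherical shell of thickness at most $Ca$, with radii in $[\frac12,2]$. It also lies in the slab $|2\xi\cdot m+|m|^2|\le2b$, which has width $2b/|m|$.

A slab of width $h$ meets each sphere of the shell in area at most $Ch$ if $d\ge3$, and at most $C\sqrt h$ if $d=2$. Therefore $|U(a,b)|\le Ca(b/|m|)^{\alpha-1}$. The claim follows, because $a\le b$ and $\alpha\le2$.

Finally, $\omega(\xi)$ is at most $4\sum4^{-j}$, summed over those $j\ge0$ with $||\xi|^2-t_g|\le2^js$. The left side of \eqref{overlap} is thus at most
\[
C\sum_{j,k\ge0}4^{-j-k}(2^{j+k}s^2)^{\alpha/2}\le Cs^\alpha .\qedhere
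\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmsingle}]
Write $\delta=\delta_g$. We must show that $\delta\le C\epsilon^{(2+\alpha)/3}$. As in \eqref{trivial}, $\delta\le\epsilon$. We may therefore assume that $\epsilon$ is small and that $\delta\ge\epsilon^2$. By \eqref{compsup} and Lemma~\ref{lemtorus},
\begin{equation}\label{few}
r_g(c)\le\nu_H(t_g+2\delta,c)-\nu_H(t_g-3\delta,c)=o(N).
\end{equation}

Choose a smooth concave function $F$ with $F'=1$ on $(-\infty,t_g-\delta]$, $F=0$ on $[t_g+\delta,\infty)$, and $|F''|\le1/\delta$. Let $T(c)=\tr F(K(c))$. We use an orthonormal eigenbasis of $K(c)$, with eigenvalues $t_i$. The Daleckii--Krein formula \cite[Section V.3]{Bha} gives
\begin{equation}\label{fsum}
T''(c)=2\tr F'(K(c))-\sum_{i,j}\Big|\frac{F'(t_i)-F'(t_j)}{t_i-t_j}\Big|\,|(B+2c)_{ij}|^2,
\end{equation}
where the quotient means $F''(t_i)$ if $t_i=t_j$.

Since $|F'|\le1$, the function $T(c)$ differs by at most $\epsilon N$ from $\sum_{\xi\in\Xi}F(|\xi+ce_1|^2)$. After division by $N$, this Riemann sum converges uniformly on $[-1,1]$ to a constant. Fix a smooth probability density $\vartheta$ supported in $[-1,1]$. Then
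\[
\Big|\int\vartheta T''\,dc\Big|=\Big|\int\vartheta''T\,dc\Big|\le C\epsilon N+o(N).
\]
On the other hand, for $\epsilon\le\frac12$ and large $L$,
\[
\tr F'(K(c))\ge\#\{\xi\in\Xi:|\xi+ce_1|^2\le\tfrac12\}\ge a_1N .
\]
So for small $\epsilon$ and large $L$, there is $c\in[-1,1]$ at which the double sum in \eqref{fsum} is at least $a_1N$.

By \eqref{few}, the terms with $t_i$ or $t_j$ in $(t_g-2\delta,t_g+2\delta)$ contribute $o(N)$. Each remaining term vanishes unless $t_i$ and $t_j$ lie on opposite sides of $t_g$. In that case, since $[K(c),B]=[W,B]$, it equals
\[
\frac{|[W,B]_{ij}|^2}{|t_i-t_j|^3}.
\]
Group these terms by the value $s=2^k\delta$, $k\ge1$, for which $\max(|t_i-t_g|,|t_j-t_g|)\in(s/2,s]$. Only finitely many values of $s$ occur, independently of $L$, and in each group $|t_i-t_j|\ge s/2$. Applying Lemma~\ref{lemshell} with $\max(s,\epsilon)$ in place of $s$, we obtain
\[
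a_1-o(1)\le C\epsilon^2\sum_ss^{-3}\max(s,\epsilon)^\alpha\le C\epsilon^{2+\alpha}\delta^{-3}.
\]
The theorem follows by letting $L\to\infty$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{corlp}]
We may assume $b=\|V\|_\infty>0$. By \eqref{trivial}, the gaps not contained in $(b,\infty)$ lie in $[-b,3b]$, so they contribute at most $(4b)^p$ for every $p\ge2$. Every other gap is, up to one point, a union of at most two intervals from $\bigcup_{k\ge0}\cG(2^kb)$. By Theorems~\ref{thmmain} and~\ref{thmsingle},
\[
\sum_{g\in\cG(2^kb)}|g|^p\le Cb^p\,2^{-k\beta(p-2)},\qquad p\ge2 .
\]
Summing over $k$ gives both statements.
\end{proof}

\section{Separable potentials}\label{secexample}

We need some standard facts about one-dimensional finite gap operators; see \cite[Chapter 1]{GH} and \cite{JM}. Let
\[
\F=[0,\infty)\setminus\bigcup_{j=1}^J(a_j,b_j),\qquad 0<a_1<b_1<\dots<a_J<b_J .
\]
There is a smooth real quasi-periodic potential $q$ such that $-d^2/dx^2+q$ has spectrum $\F$, and such that the following hold.
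\begin{enumerate}
\item[(i)] $q(x)=\sum_j(a_j+b_j-2\mu_j(x))$ with $\mu_j(x)\in[a_j,b_j]$.
\item[(ii)] The Lyapunov exponent $\gamma$ is continuous on $\bbC$, vanishes on $\F$, and is positive and harmonic on $\bbC\setminus\F$.
\item[(iii)] $\gamma(t+iy)$ is nondecreasing in $y\ge0$. On the interior of $\F$ we have $\partial_y\gamma(t+i0)=\pi k'(t)$, where $k$ is the integrated density of states.
\item[(iv)] With $\langle\cdot\rangle$ denoting the mean value,
\[
\gamma(-s^2)=s+\frac{\langle q\rangle}{2s}-\frac{\langle q^2\rangle}{8s^3}+o(s^{-3}),\qquad s\to\infty .
\]
\end{enumerate}

\begin{proof}[Proof of Example~\ref{xmplsharp}]
Let $h=1/n$ and
\[
\F=\bigcup_{j=0}^{2n-1}I_j\cup[2,\infty),\qquad I_j=\Big[jh,\Big(j+\frac1{2d}\Big)h\Big].
\]
Take $q$ as above, and put $V(x)=q(x_1)+\dots+q(x_d)$. By (i), $|q|\le2$, so $\|V\|_\infty\le2d$. The spectrum of $-\Delta+V$ is the $d$-fold sum $\F+\dots+\F$. It has no isolated points, and its part below $2$ is $\bigcup_{j=0}^{2n-1}[jh,(j+\frac12)h]$. So $\cG(1)$ is as claimed. Since $\m(V)\le d^2\langle q^2\rangle$, it remains to prove $\langle q^2\rangle\le C_dh$.

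The function $\omega\mapsto\gamma(\omega^2)$ is positive and harmonic on $\bbC_+$, with continuous compactly supported boundary values. Its Poisson representation reads
\[
\gamma(-s^2)=s+\frac1\pi\int_\bbR\frac{s\,\gamma(\omega^2)}{\omega^2+s^2}\,d\omega .
\]
Comparing with (iv) gives
\begin{equation}\label{tracef}
\langle q^2\rangle=\frac8\pi\int_0^2\sqrt t\,\gamma(t)\,dt .
\end{equation}

Let $t\in[jh,(j+1)h]$ and let $x$ be an interior point of $I_j$. Then
\[
\gamma(t)\le\gamma(t+ih)\le3\gamma(x+ih)\le3\pi h\,k'(x).
\]
The first inequality is (iii), and the second is Harnack's inequality in $\bbC_+$. The third follows from (iii), because the Poisson representation in $\bbC_+$ shows that $\gamma(x+iy)/y$ is nonincreasing in $y$.

Integrate in $t$, average in $x$ over $I_j$, and sum over $j$. This yields
\[
\int_0^2\gamma(t)\,dt\le6\pi dh\,k(2).
\]
Since $q\ge-2$, we have $k(2)\le2/\pi$. Now \eqref{tracef} gives $\langle q^2\rangle\le C_dh$.
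\end{proof}

Adding a constant to $V$ translates the spectrum and leaves the gap lengths unchanged. If $V$ is almost periodic with mean $\langle V\rangle$, Theorem~\ref{thmmain} can therefore be applied to $V-\langle V\rangle$. The right side of \eqref{main} then becomes a multiple of the variance $\langle V^2\rangle-\langle V\rangle^2$, and the energy windows are measured from $\langle V\rangle$.

\begin{thebibliography}{99}

\bibitem{AG} D. H. Armitage and S. J. Gardiner, \emph{Classical potential theory}, Springer, 2001.

\bibitem{Bha} R. Bhatia, \emph{Matrix analysis}, Springer, 1997.

\bibitem{CK} D. Chelkak and E. Korotyaev, \emph{Spectral estimates for Schr\"odinger operators with periodic matrix potentials on the real line}, Int. Math. Res. Not. (2006), Art. ID 60314.

\bibitem{DF} D. Damanik and J. Fillman, \emph{Schr\"odinger operators with thin spectra}, arXiv:2007.01402.

\bibitem{DFG} D. Damanik, J. Fillman, and A. Gorodetski, \emph{Multidimensional almost-periodic Schr\"odinger operators with Cantor spectrum}, Ann. Henri Poincar\'e \textbf{20} (2019), 1393--1402.

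\bibitem{Den} S. A. Denisov, \emph{An evolution equation as the WKB correction in long-time asymptotics of Schr\"odinger dynamics}, Comm. Partial Differential Equations \textbf{33} (2008), 307--319.

\bibitem{EGL} B. Eichinger, E. Gwaltney, and M. Luki\'c, \emph{Stahl--Totik regularity for Dirac operators}, arXiv preprint, 2020.

\bibitem{EL} B. Eichinger and M. Luki\'c, \emph{Stahl--Totik regularity for continuum Schr\"odinger operators}, arXiv:2001.00875.

\bibitem{GH} F. Gesztesy and H. Holden, \emph{Soliton equations and their algebro-geometric solutions, Vol. I}, Cambridge University Press, 2003.

\bibitem{JM} R. Johnson and J. Moser, \emph{The rotation number for almost periodic potentials}, Comm. Math. Phys. \textbf{84} (1982), 403--438.

\bibitem{KK} P. Kargaev and E. Korotyaev, \emph{Effective masses and conformal mappings}, Comm. Math. Phys. \textbf{169} (1995), 597--625.

\bibitem{KPS} Yu. Karpeshina, L. Parnovski, and R. Shterenberg, \emph{Bethe--Sommerfeld conjecture and absolutely continuous spectrum of multi-dimensional quasi-periodic Schr\"odinger operators}, arXiv:2010.05881.

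\bibitem{Kato} T. Kato, \emph{Perturbation theory for linear operators}, 2nd ed., Springer, 1976.

\bibitem{Kohn} W. Kohn, \emph{Theory of the insulating state}, Phys. Rev. \textbf{133} (1964), A171--A181.

\bibitem{Kor} E. Korotyaev, \emph{Estimates for the Hill operator, I}, J. Differential Equations \textbf{162} (2000), 1--26.

\bibitem{Kot} S. Kotani, \emph{Ljapunov indices determine absolutely continuous spectra of stationary random one-dimensional Schr\"odinger operators}, Stochastic analysis (Katata/Kyoto, 1982), North-Holland, 1984, 225--247.

\bibitem{Kuc} P. Kuchment, \emph{An overview of periodic elliptic operators}, Bull. Amer. Math. Soc. \textbf{53} (2016), 343--414.

\bibitem{MO} V. A. Marchenko and I. V. Ostrovskii, \emph{A characterization of the spectrum of the Hill operator}, Mat. Sb. \textbf{97} (1975), 540--606.

\bibitem{Par} L. Parnovski, \emph{Bethe--Sommerfeld conjecture}, Ann. Henri Poincar\'e \textbf{9} (2008), 457--508.

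\bibitem{Tho} L. E. Thomas, \emph{Time dependent approach to scattering from impurities in a crystal}, Comm. Math. Phys. \textbf{33} (1973), 335--343.

\end{thebibliography}

\end{document}
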